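\documentclass{amsart}
\usepackage{mathrsfs}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\dd}{{\: \rm d}}
\newcommand{\norm}[1]{\lVert {#1} \rVert}
\newcommand{\abs}[1]{\lvert {#1} \rvert}
\newcommand{\sprod}[2]{\langle {#1}, {#2} \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Weak type estimates for maximal functions over polydiscs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the weak type $(1,1)$ constant of the centred maximal operator over the Cartesian power $K^n$ of a
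symmetric convex body. For the polydisc in $\CC^n$ we lower the Stein--Str\"omberg bound $\calO(n \log n)$ to
$\calO(n^{3/4} \log^3 n)$, and we obtain a power saving whenever $K$ has dimension at least two and is uniformly
convex of power type. We also show that the constant is at least $n^{1/2 - o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}
For a convex body $B \subset \RR^d$, symmetric about the origin, let
\[
	A_r f(x) = \frac{1}{\abs{rB}} \int_{rB} f(x - z) \dd z, \qquad Mf(x) = \sup_{r > 0} A_r \abs{f}(x),
\]
and let $\Theta(B)$ be the best constant in the inequality
\[
	\lambda \, \abs{\{Mf > \lambda\}} \leq \Theta(B) \norm{f}_1, \qquad \lambda > 0.
\]
A classical theorem of Stein and Str\"omberg \cite{ss} says that for every such body
\begin{equation}
	\label{eq:ss}
	\Theta(B) \leq C d \log (d+1).
\end{equation}
They asked whether any dependence on the dimension is needed. For the Euclidean ball, their bound $\calO(d)$ was
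recently lowered to $\calO(\sqrt{d} \log d)$ by Spector and Stockdale \cite{spst}, and then to $\calO(\log\log d)$
by Wang, Yu, Zhang, Zhang and Zhao \cite{wang}; one version of the latter preprint contains a dimension-free
estimate.

Cartesian products behave differently. Aldaz \cite{ald} discovered that $\Theta([-1,1]^n)$ tends to infinity,
although the $L^p$ bounds for the cube, $p > 1$, do not depend on $n$, as Bourgain \cite{bou} proved later.
Aubrun \cite{aub} found the lower bound $(\log n)^{1 - o(1)}$, and Iakovlev and Str\"omberg \cite{is} raised it to
$c n^{1/4}$. The difficulty with upper bounds is the following. The uniform distributions on $r K^n$ and $r' K^n$
are almost singular as soon as $n \abs{\log(r/r')}$ is large, so a single dyadic range of radii contains about $n$
essentially different averages. The problem is to decide whether one function can profit from most of them, that
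is, whether the exponent $1$ in \eqref{eq:ss} is attained.

In this article we show that it is not attained for the complex analogue of the cube, the polydisc
$\{z \in \CC^n : \max_i \abs{z_i} \leq 1\}$. This is the case $k = 2$ of our first theorem.
\begin{maintheorem}
	\label{thm:A}
	Let $K$ be the Euclidean unit ball in $\RR^k$, $k \geq 2$. There is $C > 0$ such that for all $n \geq 2$
	\[
		\Theta(K^n) \leq C n^{3/4} (\log n)^3.
	\]
\end{maintheorem}
The saving comes from the curvature of the factor. A symmetric convex body $K$, with associated norm
$\norm{\:\cdot\:}$, is \emph{uniformly convex of power type} $q \geq 2$ if there is $c > 0$ such that
\begin{equation}
	\label{eq:uc}
	1 - \Big\lVert \frac{v_1 + v_2}{2} \Big\rVert \geq c \norm{v_1 - v_2}^q, \qquad v_1, v_2 \in \partial K.
\end{equation}
For example, the unit ball of $\ell^p_k$, $1 < p < \infty$, has this property with $q = \max\{2, p\}$.
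\begin{maintheorem}
	\label{thm:B}
	Let $K \subset \RR^k$, $k \geq 2$, be uniformly convex of power type $q$. There is $C > 0$ such that for all
	$n \geq 2$
	\[
		\Theta(K^n) \leq C n^{1 - \frac{1}{2q+2}} (\log n)^3.
	\]
\end{maintheorem}
To our knowledge, no estimate with an exponent below $1$ was known for a Cartesian power of any convex body. We
complement these theorems with a lower bound.
\begin{maintheorem}
	\label{thm:C}
	For every symmetric convex body $K \subset \RR^k$ and every $\epsilon > 0$ there is $c > 0$ such that for all
	$n \in \NN$
	\[
		\Theta(K^n) \geq c n^{1/2 - \epsilon}.
	\]
\end{maintheorem}
Thus the constants for the polydisc lie between $n^{1/2 - o(1)}$ and $n^{3/4 + o(1)}$. We do not determine the
exact exponent, and our upper bounds do not cover the real cube, see Remark \ref{rem:cube}.

The upper bounds are obtained in Section \ref{sec:upper} by differentiating $1 - e^{-A_r f}$ in $r$. The averages
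$A_r$ do not form a semigroup. Nevertheless, this concave truncation satisfies an energy inequality of the kind
familiar from parabolic equations, up to two errors. The first one is a sum of independent centred random
variables. The second one involves a single factor, and it is estimated in Section \ref{sec:nested} by means of the
Voronoi cells of a Poisson process. That estimate is a quantitative counterpart of Kneser's monotonicity property of
parallel sets \cite{kne}, and the use of a random sample together with the size of a planar graph is in the spirit of
Clarkson and Shor \cite{cs}. Theorem \ref{thm:C} is proved in Section \ref{sec:lower}. Like the constructions in
\cite{ald, aub, is}, it relies on periodic product functions and on the concentration of sums of independent
variables.

\section{Preliminaries}
\subsection{Notation}
Throughout, $K \subset \RR^k$ is a symmetric convex body, $\norm{\:\cdot\:}$ is its norm, $B = K^n$ and $d = kn$.
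Points of $\RR^d$ are written as $x = (x_1, \ldots, x_n)$ with $x_i \in \RR^k$. The letters $c$ and $C$ stand for
positive constants which may depend on $K$ and on fixed exponents, but not on $n$ or on the functions and measures
involved.

Let $\sigma$ be the cone measure on $\partial K$, that is, the law of $V/\norm{V}$ where $V$ is uniformly distributed
in $K$. The variables $V/\norm{V}$ and $\norm{V}$ are independent, and $\PP(\norm{V} \leq a) = a^k$ for
$0 \leq a \leq 1$.

\subsection{Localization of the radii}
For an interval $I \subset (0, \infty)$, let $\Theta_I(B)$ be the weak type $(1,1)$ constant of
$\sup_{r \in I} A_r \abs{f}$. Since $\abs{(1 + 1/d) r B} \leq e \abs{rB}$, the localization theorem of Naor and Tao
\cite{nt} for microdoubling spaces applies. It gives an absolute constant $C$ such that for $d \geq 2$
\[
	\Theta(B) \leq C \Big(1 + \sup_{r > 0} \Theta_{[r, dr]}(B)\Big).
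\]
The interval $[r, dr]$ is covered by $\calO(\log d)$ dilates of $[1,2]$. By scaling and the union bound,
\begin{equation}
	\label{eq:loc}
	\Theta(B) \leq C \big(1 + \Theta_{[1,2]}(B) \log d\big).
\end{equation}

\subsection{A class of convex bodies}
For $y \in \RR^k$, $\theta \in \partial K$ and $a > 0$ we set
\[
	K_a(y, \theta) = y + a \theta + a K.
\]
These balls increase with $a$, and each of them has $y$ on its boundary. Given $0 < \gamma \leq 1$, we write
$K \in \mathscr{K}_\gamma$ if there is $C > 0$ such that for every finite absolutely continuous measure $\mu$ on
$\RR^k$ and all $0 < r/2 \leq s \leq r$
\begin{equation}
	\label{eq:class}
	\int_{\RR^k} \int_{\partial K} \Big( e^{-\mu(K_s(y, \theta))} - e^{-\mu(K_r(y, \theta))} \Big)
	\dd\sigma(\theta) \dd\mu(y)
	\leq C \Big(1 - \frac{s}{r}\Big)^\gamma \mu(\RR^k).
\end{equation}
It is essential that the right-hand side is linear in the mass of $\mu$.

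\section{Nested balls}
\label{sec:nested}
The purpose of this section is to verify \eqref{eq:class} for the bodies appearing in Theorems \ref{thm:A} and
\ref{thm:B}.
\begin{theorem}
	\label{thm:geom}
	Let $k \geq 2$.
	\begin{enumerate}
	\item If $K$ is the Euclidean ball then $K \in \mathscr{K}_{1/2}$.
	\item If $K$ is uniformly convex of power type $q$ then $K \in \mathscr{K}_{1/(2q)}$.
	\end{enumerate}
\end{theorem}
We first consider a single pair of points. For $v \in \RR^k$ and $1/2 \leq s < 1$, let
\begin{align*}
	E(v, s) &= \big\{\theta \in \partial K : v \in K_1(0, \theta) \setminus K_s(0, \theta) \big\} \\
	&= \big\{\theta \in \partial K : \norm{\theta - v} \leq 1 < \norm{\theta - v/s} \big\}.
\end{align*}
This set is empty unless $0 < \norm{v} \leq 2$.
\begin{lemma}
	\label{lem:pair}
	Let $k \geq 2$. The estimate
	\begin{equation}
		\label{eq:pair}
		\sigma\big(E(v, s)\big) \leq C (1-s)^\beta, \qquad v \in \RR^k, \quad 1/2 \leq s < 1,
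	\end{equation}
	holds with $\beta = 1/q$ if $K$ is uniformly convex of power type $q$, and with $\beta = 1$ if $K$ is the
	Euclidean ball and $k \geq 3$.
\end{lemma}
\begin{proof}
	Assume \eqref{eq:uc}. For $z \in K$, let $L(z)$ be the length, in the norm $\norm{\:\cdot\:}$, of the chord
	$K \cap (z + \RR v)$. A point $\theta \in E(v, s)$ is extreme in $K$, so it is an endpoint of its chord. This
	chord contains $\theta - v$ but not $\theta - v/s$, whence $L(\theta) \leq \norm{v}/s$.

	Let $H$ be an open two-dimensional half-plane bounded by the line $\RR v$. In the plane containing $H$, the
	length $L$ is an even concave function of the coordinate transversal to $v$. It is therefore monotone in this
	coordinate on $H \cap K$. Hence the midpoint $z$ of any $\theta_1, \theta_2 \in E(v, s) \cap H$ satisfies
	$L(z) \leq \norm{v}/s$. The chord through $z$ contains both $z - v$ and $z + (1 - \norm{z}) v/\norm{v}$, thus
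	\[
		c \norm{\theta_1 - \theta_2}^q \leq 1 - \norm{z} \leq \norm{v} (1/s - 1) \leq 4 (1-s).
	\]
	The radial projection of $\partial K$ onto the Euclidean sphere is Lipschitz, and it sends $\sigma$ to a measure
	with bounded density. We have shown that the image of $E(v, s)$ meets each open meridian with poles on $\RR v$ in
	a set of diameter at most $C(1-s)^{1/q}$. Since $k \geq 2$, the poles have measure zero, and \eqref{eq:pair}
	follows by integration in spherical coordinates.

	For the Euclidean ball, $\theta \in E(v, s)$ means that
	\[
		\frac{\norm{v}}{2} \leq \Big\langle \theta, \frac{v}{\norm{v}} \Big\rangle < \frac{\norm{v}}{2s}.
	\]
	This interval has length at most $2(1-s)$, and for $k \geq 3$ the law of the scalar product has a bounded density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
	By scaling we may assume that $r = 1$ and $s < 1$. For a Borel set $Q \subset \RR^k$, let $S(Q)$ be the left-hand
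	side of \eqref{eq:class} with $y$ restricted to $Q$. Let $\Pi$ be a Poisson point process with intensity $\mu$.
	For $y \in \Pi$ we put
	\[
		\Gamma_y(a) = \big\{\theta \in \partial K : K_a(y, \theta) \cap \Pi = \{y\} \big\}.
	\]
	The Mecke formula \cite[Chapter 4]{lp} states that
	\[
		\EE \sum_{y \in \Pi} F\big(y, \Pi \setminus \{y\}\big) = \int_{\RR^k} \EE F(y, \Pi) \dd\mu(y)
	\]
	for every measurable $F \geq 0$. Consequently,
	\begin{equation}
		\label{eq:mecke}
		S(Q) = \EE \sum_{y \in \Pi \cap Q} \sigma\big(\Gamma_y(s) \setminus \Gamma_y(1)\big).
	\end{equation}
	\begin{claim}
		\label{cl:half}
		If \eqref{eq:pair} holds then $K \in \mathscr{K}_{\beta/2}$.
	\end{claim}
	To see this, let $Q$ be a unit cube. If $\theta \in \Gamma_y(s)$ and $0 < a \leq s$ then $y$ is the unique point
	of $\Pi$ nearest to $y + a\theta$. Therefore the cones
	\[
		\big\{y + a \theta : \theta \in \Gamma_y(s), \ 0 < a \leq s\big\}, \qquad y \in \Pi \cap Q,
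	\]
	are pairwise disjoint. They lie in $Q + K$ and have volumes $s^k \abs{K} \sigma(\Gamma_y(s))$. By
	\eqref{eq:mecke}, we get $S(Q) \leq C$. On the other hand, the integrand in \eqref{eq:class} does not exceed
	$\mu\big(K_1(y, \theta) \setminus K_s(y, \theta)\big)$, so
	\[
		S(Q) \leq \int_Q \int_{Q + 2K} \sigma\big(E(y' - y, s)\big) \dd\mu(y') \dd\mu(y)
		\leq C (1-s)^\beta \mu(Q + 2K)^2.
	\]
	The geometric mean of the two bounds is $C (1-s)^{\beta/2} \mu(Q + 2K)$. Summing over a partition of $\RR^k$ into
	unit cubes proves Claim \ref{cl:half}.

	Lemma \ref{lem:pair} and Claim \ref{cl:half} give (2), and also (1) for $k \geq 3$. It remains to treat the disc
	in $\RR^2$, which satisfies \eqref{eq:pair} with $\beta = 1/2$. Let us join two points of $\Pi$ by an edge if they
	lie on the boundary of an open disc containing no point of $\Pi$. Almost surely no four points of $\Pi$ lie on a
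	circle. In that case this graph, the Delaunay graph, is planar (see \cite[Chapter 9]{berg}), and so it has at
	most $3 \, \#\Pi$ edges.

	Let $\theta \in \Gamma_y(s) \setminus \Gamma_y(1)$, and take the smallest $a \in (s, 1]$ such that
	$K_a(y, \theta)$ contains a point $y' \in \Pi \setminus \{y\}$. The interior of this disc contains no point of
	$\Pi$. Hence $y$ and $y'$ are joined by an edge, and $\theta \in E(y' - y, s)$. It follows that
	\[
		\sum_{y \in \Pi} \sigma\big(\Gamma_y(s) \setminus \Gamma_y(1)\big) \leq C (1-s)^{1/2} \, \#\Pi.
	\]
	Since $\EE \, \#\Pi = \mu(\RR^2)$, formula \eqref{eq:mecke} gives \eqref{eq:class} with $\gamma = 1/2$.
\end{proof}

\section{The upper estimates}
\label{sec:upper}
In view of Theorem \ref{thm:geom}, Theorems \ref{thm:A} and \ref{thm:B} are the cases $\gamma = 1/2$ and
$\gamma = 1/(2q)$ of the next statement.
\begin{theorem}
	\label{thm:upper}
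	If $K \in \mathscr{K}_\gamma$ then for all $n \geq 2$
	\[
		\Theta(K^n) \leq C n^{\frac{1 + \gamma}{1 + 2\gamma}} (\log n)^3.
	\]
\end{theorem}
For the rest of this section we fix $K \in \mathscr{K}_\gamma$, a non-negative function $f \in C_c^\infty(\RR^d)$ and
a number $0 < h \leq 1/2$. We set
\[
	R = \sqrt{n/h} + n h^\gamma, \qquad u_r = A_r f, \qquad w_r = 1 - e^{-u_r}.
\]
The function $w_r(x)$ is smooth in $(r, x)$ and compactly supported in $x$. Moreover, $0 \leq w_r \leq 1$ and
$\norm{w_r}_1 \leq \norm{f}_1$.

\subsection{A differential inequality}
Let $1 \leq r \leq 4$, and let $Z = (Z_1, \ldots, Z_n)$ be uniformly distributed in $r K^n$. For $0 \leq a \leq r$ we
define
\[
	u_{r, i}(a, x) = \EE\big[ f(x - Z) \, ; \, \norm{Z_i} \leq a \big].
\]
This function is continuous and non-decreasing in $a$, and $u_{r,i}(r, x) = u_r(x)$. Let $\chi_i$ be the indicator of
the event $\{\norm{Z_i} > r - h\}$. Its mean $p = 1 - (1 - h/r)^k$ satisfies
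\begin{equation}
	\label{eq:p}
	h/4 \leq p \leq kh.
\end{equation}
By $Z^{(i)}$ we denote the vector obtained from $Z$ on replacing $Z_i$ with $r Z_i/\norm{Z_i}$. For $y \in \RR^d$ we
abbreviate $X = y + Z$ and $X^{(i)} = y + Z^{(i)}$. Finally, for a Borel function $\Psi : \RR^d \to [0, 1]$ we put
\[
	I_i(\Psi) = \int_{\RR^d} f(y) \,
	\EE\Big[ \chi_i \Big( \Psi(X^{(i)}) e^{-u_{r,i}(\norm{Z_i}, X)} - \Psi(X) e^{-u_r(X)} \Big) \Big] \dd y.
\]
\begin{lemma}
	\label{lem:diff}
	For every $1 \leq r \leq 4$ and every Borel function $\Psi : \RR^d \to [0,1]$,
	\[
		\frac{r}{k} \int_{\RR^d} \Psi \, \partial_r w_r \dd x
		\geq \frac{1}{p} \sum_{i = 1}^n I_i(\Psi) - C R \norm{f}_1.
	\]
\end{lemma}
\begin{proof}
	Using polar coordinates in each factor, we find
	\[
		\partial_r u_r(x) = \frac{k}{r} \sum_{i = 1}^n \Big( \EE f\big(x - Z^{(i)}\big) - \EE f(x - Z) \Big).
	\]
	Let $T = \Psi e^{-u_r}$. Since $\partial_r w_r = e^{-u_r} \partial_r u_r$, a change of variables gives
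	\[
		\frac{r}{k} \int_{\RR^d} \Psi \, \partial_r w_r \dd x
		= \sum_{i = 1}^n \int_{\RR^d} f(y) \, \EE\big[ T(X^{(i)}) - T(X) \big] \dd y.
	\]
	The vector $Z^{(i)}$ is independent of $\chi_i$, so $\EE T(X^{(i)}) = p^{-1} \EE[\chi_i T(X^{(i)})]$. The variables
	$\chi_1, \ldots, \chi_n$ are independent and $0 \leq T \leq 1$. Thus, by the Cauchy--Schwarz inequality and
	\eqref{eq:p},
	\[
		\bigg| \EE\Big[ T(X) \sum_{i = 1}^n \Big(\frac{\chi_i}{p} - 1\Big) \Big] \bigg|
		\leq \sqrt{n/p} \leq 2 \sqrt{n/h}.
	\]
	Therefore,
	\begin{multline}
		\label{eq:step}
		\frac{r}{k} \int_{\RR^d} \Psi \, \partial_r w_r \dd x \\
		\geq \frac{1}{p} \sum_{i = 1}^n \int_{\RR^d} f(y) \, \EE\big[ \chi_i \big( T(X^{(i)}) - T(X) \big) \big] \dd y
		- 2 \sqrt{n/h} \, \norm{f}_1.
	\end{multline}
	\begin{claim}
		\label{cl:fibre}
		The difference $\Delta_i = e^{-u_{r,i}(\norm{Z_i}, X)} - e^{-u_r(X^{(i)})}$ is non-negative, and
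		\[
			\int_{\RR^d} f(y) \, \EE[\chi_i \Delta_i] \dd y \leq C p h^\gamma \norm{f}_1.
		\]
	\end{claim}
	For the proof we write $x = (x_i, x')$, where $x'$ collects the remaining factors, and we introduce the measures
	\[
		{\rm d}\mu_{x'}(v) = \abs{rK}^{-1} \, \EE f(v, x' - Z') \dd v
	\]
	on $\RR^k$. As $K$ is symmetric, $u_{r,i}(a, x) = \mu_{x'}(x_i + aK)$. Let $Z_i = s \theta$ with $s = \norm{Z_i}$.
	The $i$th components of $X$ and $X^{(i)}$ are $y_i + s\theta$ and $y_i + r \theta$, and the other components of
	both form the vector $X'$. Hence
	\[
		\Delta_i = e^{-\mu_{X'}(K_s(y_i, \theta))} - e^{-\mu_{X'}(K_r(y_i, \theta))} \geq 0.
	\]
	For every Borel function $G \geq 0$ we have
	\[
		\int_{\RR^d} f(y) \, \EE G(y_i, X') \dd y
		= \abs{rK} \int_{\RR^{d-k}} \int_{\RR^k} G(v, x') \dd\mu_{x'}(v) \dd x'.
	\]
	The variables $s$, $\theta$ and $Z'$ are independent, and $\theta$ has the law $\sigma$. Conditionally on
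	$s \in (r - h, r]$, we may therefore apply \eqref{eq:class} to each $\mu_{x'}$, obtaining
	\[
		\int_{\RR^d} f(y) \, \EE[\Delta_i \mid s] \dd y
		\leq C h^\gamma \abs{rK} \int_{\RR^{d-k}} \mu_{x'}(\RR^k) \dd x' = C h^\gamma \norm{f}_1.
	\]
	Integration over the event $\{s > r - h\}$ proves Claim \ref{cl:fibre}.

	The $i$th integral on the right-hand side of \eqref{eq:step} equals
	\[
		I_i(\Psi) - \int_{\RR^d} f(y) \, \EE\big[ \chi_i \Psi(X^{(i)}) \Delta_i \big] \dd y.
	\]
	By Claim \ref{cl:fibre} this is at least $I_i(\Psi) - C p h^\gamma \norm{f}_1$, and the lemma follows.
\end{proof}

\subsection{Regularity in the radius}
\begin{theorem}
	\label{thm:reg}
	For every $0 < \eta \leq 1$,
	\[
		\int_1^3 \norm{w_{\rho + \eta} - w_\rho}_2^2 \dd\rho \leq C \eta R \norm{f}_1.
	\]
\end{theorem}
\begin{proof}
	For $1 \leq r \leq 4$ we define
	\[
		D_{r,i}(x) = e^{-u_{r,i}(r - h, x)} - e^{-u_r(x)}, \qquad
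		\calE(r) = \frac{1}{h} \sum_{i = 1}^n \norm{D_{r,i}}_2^2.
	\]
	We shall use Lemma \ref{lem:diff} twice, together with the identity
	\begin{equation}
		\label{eq:stieltjes}
		\int_{\RR^d} f(y) \, \EE\big[ \chi_i G(\norm{Z_i}, X) \big] \dd y
		= \int_{\RR^d} \int_{r-h}^r G(a, x) \, {\rm d}_a u_{r,i}(a, x) \dd x,
	\end{equation}
	which holds for every Borel function $G \geq 0$ by the substitution $x = y + Z$.

	First we take $\Psi = 1$. In the inner integral of \eqref{eq:stieltjes} we substitute
	$t = e^{-u_{r,i}(a, x)}$. Since $t \leq 1$, we get
	\[
		I_i(1) = \int_{\RR^d} \int_{e^{-u_r(x)}}^{e^{-u_r(x)} + D_{r,i}(x)} \big(t - e^{-u_r(x)}\big)
		\frac{{\rm d} t}{t} \dd x
		\geq \frac{1}{2} \norm{D_{r,i}}_2^2.
	\]
	By Lemma \ref{lem:diff} and \eqref{eq:p},
	\[
		\frac{\rm d}{{\rm d} r} \int_{\RR^d} w_r \dd x \geq c \, \calE(r) - C R \norm{f}_1.
	\]
	As $0 \leq \int w_r \dd x \leq \norm{f}_1$ and $R \geq 1$, integration over $[1,4]$ gives the energy estimate
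	\begin{equation}
		\label{eq:energy}
		\int_1^4 \calE(r) \dd r \leq C R \norm{f}_1.
	\end{equation}

	Next we take $\Psi = w_\rho$, where $1 \leq \rho \leq 4$. If $\chi_i = 1$ then $X^{(i)}$ differs from $X$ only in
	the $i$th factor, by a vector of norm at most $h$. Thus $X_i + (\rho - h) K \subset X^{(i)}_i + \rho K$, and
	$u_\rho(X^{(i)}) \geq u_{\rho, i}(\rho - h, X)$. In other words,
	\[
		w_\rho(X^{(i)}) \geq w_\rho(X) - D_{\rho, i}(X).
	\]
	Since $w_\rho \geq 0$ and $u_{r,i}(\norm{Z_i}, X) \leq u_r(X)$, it follows from \eqref{eq:stieltjes} that
	\begin{align*}
		I_i(w_\rho)
		&\geq - \int_{\RR^d} f(y) \, \EE\big[ \chi_i D_{\rho, i}(X) e^{-u_r(X)} \big] \dd y \\
		&= - \int_{\RR^d} D_{\rho, i}(x) e^{-u_r(x)} \big( u_r(x) - u_{r,i}(r - h, x) \big) \dd x \\
		&\geq - \int_{\RR^d} D_{\rho, i}(x) D_{r, i}(x) \dd x,
	\end{align*}
	the last step being a consequence of $t \leq e^t - 1$. By Lemma \ref{lem:diff} and \eqref{eq:p},
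	\begin{equation}
		\label{eq:cross}
		- \int_{\RR^d} w_\rho \, \partial_r w_r \dd x \leq C \big( \calE(\rho) + \calE(r) + R \norm{f}_1 \big).
	\end{equation}

	Finally, for $1 \leq \rho \leq 3$ we write
	\[
		\norm{w_{\rho + \eta} - w_\rho}_2^2
		= \big( \norm{w_{\rho + \eta}}_2^2 - \norm{w_\rho}_2^2 \big)
		- 2 \int_\rho^{\rho + \eta} \int_{\RR^d} w_\rho \, \partial_r w_r \dd x \dd r,
	\]
	and we integrate in $\rho$ over $[1,3]$. The bracket contributes at most
	\[
		\int_3^{3 + \eta} \norm{w_\rho}_2^2 \dd\rho \leq \eta \norm{f}_1.
	\]
	By \eqref{eq:cross}, the last term contributes at most
	\[
		C \eta \Big( \int_1^4 \calE(r) \dd r + R \norm{f}_1 \Big).
	\]
	Now \eqref{eq:energy} gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
	We apply a dyadic chaining of the Rademacher--Menshov type. Let $N$ be the smallest integer with $2^N \geq d$. For
	$1 \leq r \leq 2$ and $0 \leq j \leq N$ we set
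	\[
		m_j(r, x) = 2^j \int_r^{r + 2^{-j}} w_\rho(x) \dd\rho.
	\]
	For $j < N$ and $\eta_j = 2^{-j-1}$ we have
	\[
		m_j(r, x) - m_{j+1}(r, x) = 2^j \int_r^{r + \eta_j} \big( w_{\rho + \eta_j}(x) - w_\rho(x) \big) \dd\rho.
	\]
	By the Cauchy--Schwarz inequality, the square of this difference is at most
	\[
		G_j(x) = \frac{1}{\eta_j} \int_1^3 \big( w_{\rho + \eta_j}(x) - w_\rho(x) \big)^2 \dd\rho.
	\]
	The function $G_j$ does not depend on $r$, and $\norm{G_j}_1 \leq C R \norm{f}_1$ by Theorem \ref{thm:reg}.

	Suppose that $u_r(x) > 1$ for some $r \in [1,2]$. For $r \leq \rho \leq r + 1/d$ we then have
	$u_\rho(x) \geq (r/\rho)^d u_r(x) \geq 1/e$, so that $m_N(r, x) \geq 1 - e^{-1/e} > 1/4$. Hence
	\[
		\int_1^3 w_\rho(x) \dd\rho > \frac{1}{8}
		\qquad \text{or} \qquad
		N \sum_{j = 0}^{N-1} G_j(x) > \frac{1}{64}.
	\]
	By Markov's inequality,
	\[
		\Big| \Big\{ \sup_{1 \leq r \leq 2} A_r f > 1 \Big\} \Big| \leq C N^2 R \norm{f}_1.
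	\]
	Other levels follow by homogeneity. Since $\sup_{1 \leq r \leq 2} A_r \abs{f} \leq 2^d A_2 \abs{f}$, the
	inequality extends by approximation to all non-negative $f \in L^1(\RR^d)$. Thus
	$\Theta_{[1,2]}(K^n) \leq C R (\log n)^2$. For $h = \frac{1}{2} n^{-1/(1 + 2\gamma)}$ we have
	$R \leq C n^{(1+\gamma)/(1+2\gamma)}$, and it remains to use \eqref{eq:loc}.
\end{proof}

\begin{remark}
	\label{rem:cube}
	The interval $[-1,1]$ belongs to no class $\mathscr{K}_\gamma$. Indeed, let $\mu$ consist of two very narrow bumps
	of unit mass at distance $r + s$. Then the left-hand side of \eqref{eq:class} is bounded away from zero, however
	close $s < r$ is to $r$. For a fixed $\mu$ this effect disappears after averaging in $r$, but the measures
	$\mu_{x'}$ in Claim \ref{cl:fibre} themselves depend on $r$. We do not know whether
	$\Theta([-1,1]^n) = \calO(n^{1-c})$ for some $c > 0$.
\end{remark}

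\section{The lower estimate}
\label{sec:lower}
The test function has two parts. The first one is close to a point mass, and it makes different radii act on disjoint
sets. Its averages decay exponentially fast in the radius. The second part is periodic, and it is designed to cancel
this decay to a high order.

We fix $J \in \NN$; the constants below may depend on $J$. Let
\[
	\phi(\xi) = \frac{1}{\abs{K}} \int_K \cos \sprod{\xi}{v} \dd v.
\]
There is $\xi_0 \in \RR^k$ with $\phi(\xi_0) = 0$. Otherwise $\phi$ would be positive. Being the Fourier transform of a
bounded integrable function, it would then be integrable, and the indicator of $K$ would agree almost everywhere with
a continuous function. We set
\[
	g(t) = \big( \phi(t \xi_0) \phi(2 t \xi_0) \big)^J,
\]
and for $\abs{a} < 1$
\[
	H(a) = \frac{1}{2\pi} \int_0^{2\pi} (1 + a \cos \vartheta) \log (1 + a \cos \vartheta) \dd\vartheta.
\]
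Both functions are real analytic, $\abs{g} \leq 1$, and $H(a) = a^2/4 + \calO(a^4)$.
\begin{lemma}
	\label{lem:flat}
	There are $0 < \delta \leq 1/2$, $b \in \RR$, and finitely many numbers $t_l \in [1/2, 1]$ and $a_l \geq 0$, such
	that for $1 \leq r \leq 2$
	\[
		\sum_l a_l H\big(\delta g(t_l r)\big) - k \log r = b + \calO\big((r-1)^{J+1}\big).
	\]
\end{lemma}
\begin{proof}
	The analytic function $U(\tau) = g(e^\tau)^2$ is not identically zero, because $g(0) = 1$. It has zeros of order at
	least $J$ at both ends of the interval $[-\log 2, 0]$. We show that the convex cone generated by the vectors
	\[
		\big(U'(\tau), \ldots, U^{(J)}(\tau)\big), \qquad -\log 2 \leq \tau \leq 0,
	\]
	is all of $\RR^J$. If not, there is a non-zero $(c_1, \ldots, c_J)$ such that $\sum_{j=1}^J c_j U^{(j)} \geq 0$ on
	this interval. The integral of this function over the interval is zero, so the function vanishes there. Then $U$
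	solves a linear differential equation of order at most $J$ with zero Cauchy data at $\tau = 0$. This forces
	$U \equiv 0$, a contradiction.

	Hence we can select finitely many points $\tau_l = \log t_l$ such that the origin is interior to the convex hull of
	the corresponding vectors. This property is stable under small perturbations. As $\delta$ tends to zero,
	$4 \delta^{-2} H\big(\delta g(t_l e^\tau)\big)$ converges to $U(\tau_l + \tau)$, locally uniformly with all
	derivatives in $\tau$. Therefore, for a sufficiently small $\delta$, there are $a_l \geq 0$ for which the first
	$J$ derivatives of $\sum_l a_l H\big(\delta g(t_l e^\tau)\big)$ at $\tau = 0$ are $k, 0, \ldots, 0$. Taylor's
	formula with $\tau = \log r$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
	Since $\Theta(K^n) \geq 1$, we may assume that $n$ is large. Let $m$ be the largest integer with
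	$m \big(1 + 2J \sum_l a_l\big) < n$, so that $m \geq cn$. We write $x = (x', x'')$, where $x'$ consists of the
	first $m$ factors. Among the other factors we select disjoint groups of size $2J$, with $\lfloor a_l m \rfloor$
	groups of type $l$ for each $l$. To a group $\alpha$ of type $l$, with variables $v_1, \ldots, v_{2J} \in \RR^k$, we
	attach the number $t_\alpha = t_l$ and the phase
	\[
		\vartheta_\alpha(x'') = t_\alpha \sum_{j = 1}^J \sprod{\xi_0}{v_j + 2 v_{J + j}}.
	\]
	For $r \geq 0$ let
	\[
		F_r(x'') = \prod_\alpha \big( 1 + \delta g(t_\alpha r) \cos \vartheta_\alpha(x'') \big).
	\]
	By the definition of $g$, the average of $F_0$ over $x'' + r K^{n-m}$ equals $F_r(x'')$.

	In each group we pick a real coordinate on which the phase depends. Let $Q \subset \RR^{k(n-m)}$ be a rectangular
	box whose side in each picked coordinate is a multiple of the corresponding period. Under the normalized Lebesgue
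	measure $\PP$ on $Q$, the phases are independent and uniform modulo $2\pi$. We define
	\[
		f(x) = \frac{\mathbf{1}_{(2m)^{-1} K^m}(x')}{\abs{(2m)^{-1} K^m}} \,
		F_0(x'') \, \mathbf{1}_{Q + 2K^{n-m}}(x'').
	\]
	If all sides of $Q$ are long enough then $\norm{f}_1 \leq 2 \abs{Q}$.

	Let $N = \lfloor m^{1 - 1/(2J+2)} \rfloor$. For $1 \leq j \leq N$ we put $r_j = 1 + j/m$ and
	\[
		E_j = \Big(r_j - \frac{1}{2m}\Big) K^m \setminus \Big(r_j - \frac{1}{m}\Big) K^m.
	\]
	These sets are pairwise disjoint, and
	\begin{equation}
		\label{eq:shell}
		\frac{\abs{E_j}}{\abs{r_j K^m}}
		= \Big(1 - \frac{1}{2 m r_j}\Big)^{km} - \Big(1 - \frac{1}{m r_j}\Big)^{km} \geq c.
	\end{equation}
	For $x' \in E_j$ and $x'' \in Q$ we have $A_{r_j} f(x) = Y_j(x'')$, where
	\[
		Y_j = \frac{F_{r_j}}{\abs{r_j K^m}}.
	\]

	Let $\PP_j$ be the probability measure with density $F_{r_j}$ with respect to $\PP$. Under $\PP_j$ the phases are
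	still independent. Thus $\log F_{r_j}$ is a sum of $\calO(m)$ independent variables bounded by $\log 2$, and the
	variance of $\log Y_j$ is $\calO(m)$. Since $(r_j - 1)^{J+1} \leq m^{-1/2}$, Lemma \ref{lem:flat} shows that the
	mean of $\log Y_j$ is
	\[
		\sum_l \lfloor a_l m \rfloor H\big(\delta g(t_l r_j)\big) - km \log r_j - m \log \abs{K}
		= m \big(b - \log \abs{K}\big) + \calO\big(\sqrt{m}\big),
	\]
	uniformly in $j$. By Chebyshev's inequality there is an interval of length $\calO(\sqrt{m})$, the same for all $j$,
	which contains $\log Y_j$ with $\PP_j$-probability at least $1/2$. Covering it by unit intervals, we find
	$\lambda > 0$ such that
	\begin{equation}
		\label{eq:band}
		\sum_{j = 1}^N \PP_j\big(\lambda < Y_j \leq e \lambda\big) \geq c \frac{N}{\sqrt{m}}.
	\end{equation}
	On the event $\{Y_j \leq e\lambda\}$ the density $F_{r_j}$ is at most $e \lambda \abs{r_j K^m}$. Hence, by
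	\eqref{eq:shell} and \eqref{eq:band},
	\begin{align*}
		\lambda \, \abs{\{Mf > \lambda\}}
		&\geq \abs{Q} \sum_{j = 1}^N \lambda \abs{E_j} \, \PP\big(\lambda < Y_j \leq e \lambda\big) \\
		&\geq c \abs{Q} \sum_{j = 1}^N \PP_j\big(\lambda < Y_j \leq e \lambda\big)
		\geq c \, n^{\frac{1}{2} - \frac{1}{2J+2}} \norm{f}_1.
	\end{align*}
	Taking $J$ with $1/(2J+2) \leq \epsilon$ proves the theorem.
\end{proof}

\begin{thebibliography}{10}

\bibitem{ald}
J.M. Aldaz, \emph{The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the
dimension}, Ann. of Math. \textbf{173} (2011), 1013--1023.

\bibitem{aub}
G.~Aubrun, \emph{Maximal inequality for high-dimensional cubes}, Confluentes Math. \textbf{1} (2009), 169--179.

\bibitem{berg}
M.~de~Berg, O.~Cheong, M.~van Kreveld, and M.~Overmars, \emph{Computational geometry: algorithms and applications},
third ed., Springer, 2008.

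\bibitem{bou}
J.~Bourgain, \emph{On the Hardy--Littlewood maximal function for the cube}, Israel J. Math. \textbf{203} (2014),
275--293.

\bibitem{cs}
K.L. Clarkson and P.W. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput.
Geom. \textbf{4} (1989), 387--421.

\bibitem{is}
A.S. Iakovlev and J.-O. Str\"omberg, \emph{Lower bounds for the weak type $(1,1)$ estimate for the maximal function
associated to cubes in high dimensions}, Math. Res. Lett. \textbf{20} (2013), 907--918.

\bibitem{kne}
M.~Kneser, \emph{\"Uber den Rand von Parallelk\"orpern}, Math. Nachr. \textbf{5} (1951), 241--251.

\bibitem{lp}
G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.

\bibitem{nt}
A.~Naor and T.~Tao, \emph{Random martingales and localization of maximal inequalities}, J. Funct. Anal. \textbf{259}
(2010), 731--779.

\bibitem{spst}
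D.~Spector and C.B. Stockdale, \emph{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is
$O(\sqrt{n} \log n)$}, arXiv:2609.05377, 2026.

\bibitem{ss}
E.M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\mathbb{R}^n$ for large $n$}, Ark. Mat.
\textbf{21} (1983), 259--269.

\bibitem{wang}
Z.~Wang, J.~Yu, F.~Zhang, X.~Zhang, and S.~Zhao, \emph{The Lebesgue differentiation theorem in infinite dimensions},
arXiv:2612.15441, 2026.

\end{thebibliography}
\end{document}
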